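\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\makeatletter
\let\c@equation\c@subsubsection
\let\theequation\thesubsubsection
\makeatother
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}

\newcommand{\sssec}{\subsubsection}
\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\newcommand{\Z}{\mathbf Z}
\newcommand{\tZ}{\widetilde{\mathbf Z}}
\newcommand{\T}{\mathbf T}
\newcommand{\G}{\mathbf G}
\newcommand{\HH}{\mathbf H}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\bB}{\mathbf B}
\newcommand{\sA}{\mathcal A}
\newcommand{\sN}{\mathcal N}
\newcommand{\sW}{\mathcal W}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Pre}{\mathrm{PSh}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Pair}{\mathrm{Pair}}
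\newcommand{\Germ}{\mathrm{Germ}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Lmot}{L_{\mathrm{mot}}}
\newcommand{\Lhtp}{L_{\A^1}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\thin}{\mathrm{thin}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\crs}{\mathrm{cr}}
\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\title{Motivic iterated loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize $n$-fold $\P^1$-loop spaces over a perfect field of any characteristic, for every finite $n\geq 2$ and without connectivity assumptions. The relevant structure is that of an \emph{$n$-framed space}: a product-preserving presheaf on an ordinary category whose objects are finite families of points in $\A^n$. Up to equivalence of their configuration spaces, grouplike $n$-framed spaces form the $\infty$-category of pointed motivic spaces generated under colimits by $n$-fold $\P^1$-suspensions. For $n=1$ we obtain the corresponding statement for connected loop spaces.
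\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When does a motivic space admit $n$ deloopings with respect to $\P^1$, for a given finite $n$? We show that for $n\geq 2$ this happens exactly when it is a grouplike space of labeled configurations of points in $\A^n$. We first recall the topological theorem on which this statement is modeled.

\subsection{Iterated loop spaces in ordinary homotopy theory}

\sssec{}
Consider the space of finite subsets of $\mathbf R^n$ with labels in a pointed space $X$, where a point disappears when its label reaches the base point. It has a scanning map to $\Omega^n\Sigma^nX$, which is an equivalence for connected $X$ and a group completion in general \cite{May,Segal}. One can also let points collide, according to some rule for combining their labels \cite{Segal,McDuff,Salvatore}. Such a rule has an $n$-fold classifying space, whose $n$-fold loop space is the configuration space precisely when the components of the latter form a group. All $n$-fold loop spaces arise in this way.

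\subsection{The motivic recognition principle}

\sssec{}
Let $k$ be a perfect field. In answer to a question of Voevodsky \cite[Section 8]{Voevodsky}, Elmanto, Hoyois, Khan, Sosnilo, and Yakerson identified very effective motivic spectra with grouplike motivic spaces with framed transfers \cite[Theorem 3.5.14]{EHKSY}:
\begin{equation}\label{eq:stable}
\SH^{\mathrm{veff}}(k)\simeq \HH^{\mathrm{fr}}(k)^\gp .
\end{equation}
Their proof uses the theory of framed motives \cite{GP,AGP}. Druzhinin has since extended that theory to imperfect fields \cite{Druzhinin}, and Hoyois has shown that motivic spectra and framed motivic spectra agree over every scheme \cite{HoyoisLoc}.

All of these results concern infinitely many deloopings. A framed correspondence of level $n$ does define a point of an $n$-fold loop space, but levels add under composition, so there is no evident category of correspondences of level $n$. We get around this by making the support part of the object.

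\sssec{}
For a smooth $k$-scheme $V$ and a closed subset $Z$, write $[V,Z]$ for the pointed Nisnevich sheaf of sets $V/(V-Z)$. By Voevodsky's lemma \cite[Corollary A.1.5]{EHKSY}, a morphism $[V,Z]\to[V',Z']$ consists of a closed subset $Z_0\subset Z$, called its \emph{support}, and a map $f$ from an \'etale neighborhood of $Z_0$ to $V'$, taken up to refinement, such that $f^{-1}(Z')=Z_0$.

Let $\Disc_n$ be the ordinary category of the sheaves $[\A^n_U,Z]$, with $U\in\Sm_k$ and $Z$ finite over $U$. It receives a functor from $\Sm_{k+}$, sending $U_+$ to $[\A^n_U,0]=\T^n\wedge U_+$, where $\T^n=[\A^n,0]$ is motivically equivalent to $(\P^1)^{\wedge n}$.

\begin{defn}\label{def:main}
An \emph{$n$-framed space} is an object $\sA$ of $\Pre_\Sigma(\Disc_n)$, that is, a presheaf of spaces taking finite coproducts to products. Its presheaf of \emph{configurations} and its \emph{underlying motivic space} are
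\[
C\sA(U)=\colim_{Z\subset\A^n_U\text{ finite over }U}\sA[\A^n_U,Z],\qquad |\sA|=\Lmot C\sA .
\]
Configurations $a,b$ with disjoint supports have a union $a\sqcup b$. We call $\sA$ \emph{grouplike} if $\pi_0|\sA|$ admits a structure of strictly $\A^1$-invariant sheaf of abelian groups such that $[a\sqcup b]=[a]+[b]$.
\end{defn}

Let $\sW$ be the class of maps inducing equivalences of underlying motivic spaces. The obvious functor $\Disc_n\to\HH(k)_*$ has a colimit-preserving extension $\bB\colon\Pre_\Sigma(\Disc_n)\to\HH(k)_*$, and there is a natural \emph{scanning map}
\[
\alpha\colon|\sA|\to\Omega^n_\T\bB\sA .
\]
Let $\HH_n(k)\subset\HH(k)_*$ be the full subcategory generated under colimits by the spaces $\T^n\wedge U_+$ for $U\in\Sm_k$.

\begin{thm}[Recognition Principle]\label{thm:main}
Let $k$ be a perfect field and let $n\geq 2$.

\noindent{\em(i)} The scanning map of an $n$-framed space $\sA$ is an equivalence if and only if $\sA$ is grouplike.

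\noindent{\em(ii)} A pointed motivic space $X$ is an $n$-fold $\P^1$-loop space if and only if it extends along $\Sm_{k+}\to\Disc_n$ to a grouplike $n$-framed space $\sA$ such that $X\to|\sA|$ is an equivalence.

\noindent{\em(iii)} The functor $\bB$ induces an equivalence of $\infty$-categories
\[
\Pre_\Sigma(\Disc_n)^\gp[\sW^{-1}]\simeq\HH_n(k),
\]
under which $|-|$ corresponds to $\Omega^n_\T$.
\end{thm}

For connected loop spaces the case $n=1$ can be included. Let $\HH_n^+(k)$ be generated under colimits by the spaces $S^1\wedge\T^n\wedge U_+$.

\begin{thm}\label{thm:connected}
Let $k$ be a perfect field and let $n\geq 1$. The connected $n$-fold $\P^1$-loop spaces are exactly the underlying spaces of objectwise connected $n$-framed spaces, and $\bB$ exhibits $\HH_n^+(k)$ as the localization of the latter at $\sW$.
\end{thm}

\sssec{}
Letting $n$ grow, we reobtain the theorems of \cite{GP,AGP} from which \eqref{eq:stable} is deduced; see Section~\ref{sec:app}. Two questions are not settled here. We do not treat disconnected loop spaces for $n=1$. Also, strict $\A^1$-invariance of $\pi_0$ is part of Definition~\ref{def:main}, as it is in the recognition principle for $S^1$-spectra \cite[\S3.1]{EHKSY}. It is a necessary condition, but we do not know whether it holds whenever $\pi_0$ is a group, as is the case for $n=\infty$.

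\subsection{Framed configurations}

\sssec{}
For finite $n$, the closest results in the literature concern particular loop spaces or a stable range. Cazanave compared pointed rational functions with the components of $\Omega_{\P^1}\P^1$ \cite{Cazanave}, Horel studied a scanning map for configurations on the line \cite{Horel}, and Bachmann described $\G_m$-loop spaces of reductive groups by affine Grassmannians \cite{Bachmann}. Asok, Bachmann, and Hopkins proved a suspension theorem for $\P^1$ \cite{ABH}, and Bachmann and Hopkins computed the motivic homology of certain $\P^1$-loop spaces \cite{BH}.

\sssec{}
Our proof uses neither framed motives nor resolution of singularities. Its first half treats objectwise simply connected $\sA$. By a Postnikov argument this is a statement about sheaves of abelian groups, and the main problem is that a family of points which is quasi-finite over the base can acquire infinite fibers in its closure. We handle it with two ideas from the theory of higher Chow groups: the blow-ups of faces of Bloch \cite{Bloch} and the generic perturbations of Suslin \cite{Suslin}.

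The second half removes the connectivity assumption. In topology one would use the little discs structure and the group completion theorem, but in algebraic geometry there are no little discs. We add two configurations by placing one of them infinitely far away and specializing. This gives $|\sA|$ a multiplication, though no higher coherences. We then regard the scanning maps of the sums $\sA\vee\dots\vee\sA$ as a map of functors on finite pointed sets. Since points collide in codimension $n\geq2$, these functors have polynomial homology, and an argument in the spirit of Goodwillie's calculus \cite{Goodwillie} reduces us to the first half.

\subsection{Outline of the paper}
Section~\ref{sec:framed} constructs the scanning map. Section~\ref{sec:moving} contains the moving lemmas and the simply connected case. Section~\ref{sec:adding} constructs the multiplication. Theorems \ref{thm:main} and~\ref{thm:connected} are proved in Section~\ref{sec:recognition}, and Section~\ref{sec:app} returns to infinite loop spaces.

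\subsection{Conventions and notation}
The field $k$ is perfect unless we say otherwise, and $\Sm_k$ consists of the separated smooth $k$-schemes of finite type. Presheaves are extended to essentially smooth schemes by continuity. A \emph{local} scheme is the henselization of a smooth scheme at a point. Sheaves, cohomology, $\pi_i$, and connectivity refer to the Nisnevich topology, except when we write ``objectwise''. We write $\G=(\G_m,1)$, so that $\Omega^n_\T\simeq\Omega^n\Omega^n_\G$ on motivic spaces.

Presheaves of complexes take values in the derived $\infty$-category of $\Z$, and their motivic localization is denoted by $L$. Sheaves of complexes are closed under colimits of presheaves, so $L=\Lhtp L_{\mathrm{nis}}$. We write $\Z[X]$ and $\tZ[X]$ for the chains and reduced chains on $X$.

\section{\texorpdfstring{$n$}{n}-Framed spaces}\label{sec:framed}

In this section we describe configurations locally, collect what we need about connected motivic spaces, and show that every $n$-fold loop space is an underlying space.

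\subsection{Configurations}

\sssec{}\label{sssec:pair}
Let $\Pair_n\supset\Disc_n$ be the category of all $[V,Z]$ with $Z$ of codimension $\geq n$. Both categories are pointed and closed under wedge sums, and
$[V,Z_1\sqcup Z_2]=[V,Z_1]\vee[V,Z_2]$.
This is what defines $a\sqcup b$. Translation by $v\in\A^n(U)$ gives an operation $a\mapsto a+v$ on $C\sA(U)$.

The functors $C$, $|-|$, and $\bB$ are defined on $\Pre_\Sigma(\Pair_n)$ by the same formulas, and they are unchanged by left Kan extension from $\Disc_n$. Being a filtered colimit of evaluations, $C$ preserves sifted colimits and finite limits.

\sssec{}\label{sssec:stalks}
Let $U$ be local with closed point $u$. Every scheme finite over $U$ is a finite sum of henselian local schemes. Hence $C\sA(U)$ is a weak product
\begin{equation}\label{eq:stalk}
C\sA(U)\simeq{\prod_z}'\sA_z ,
\end{equation}
where $z$ runs over the closed points of $\A^n_u$ and $\sA_z$ is the colimit of $\sA[\A^n_U,Z]$ over the $Z$ with closed fiber $\{z\}$. The functor $\sA\mapsto\sA_z$ to pointed spaces preserves sifted colimits. It also preserves finite sums of representables, since a nonempty closed subset of such a $Z$ is connected. So it preserves all colimits.

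\sssec{}\label{sssec:colors}
For $S\in\Fin_*$, let $S\wedge\sA$ be the sum of copies of $\sA$ indexed by $S-*$. We refer to these indices as \emph{colors}. By \eqref{eq:stalk}, a configuration in $S\wedge\sA$ is locally a disjoint union of configurations of a single color.

For a finite pointed simplicial set $K$, let $K\wedge\sA$ be the realization of $K_\bullet\wedge\sA$. It is objectwise $(m-1)$-connected if $K_p=*$ for $p<m$. The objectwise $(m-1)$-connected objects are generated under colimits by the $S^m\wedge h$ with $h$ representable: they are closed under colimits, and the functors $\Maps(S^m\wedge h,-)$ are jointly conservative on them.

\subsection{Connected motivic spaces}

\sssec{}\label{sssec:morel}
We use the following theorems, which are mostly due to Morel. See also the summary in \cite[\S2.1]{ABH}.
\begin{enumerate}
\item[(M1)] The functors $\Lmot$ and $L$ preserve connectivity, and $\pi_0X\to\pi_0\Lmot X$ is an epimorphism. A motivic space whose $\pi_0$ is a point on all finitely generated fields is connected. See \cite[Theorem 6.38]{Morel}, \cite[\S6.1]{MorelConn}, and \cite[\S2, Corollary 3.22]{MV}.
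\item[(M2)] The sheaves $\pi_i$, $i\geq1$, of a pointed motivic space are strongly $\A^1$-invariant, and a pointed connected sheaf with this property is a motivic space. Strongly $\A^1$-invariant sheaves are unramified, so their sections are detected on infinite finitely generated fields. The abelian ones are strictly $\A^1$-invariant, and they are closed under kernels, cokernels, and extensions. See \cite[Theorems 5.46 and 6.1]{Morel} and \cite[\S2.2]{AWW}.
\item[(M3)] The functor $\Lmot$ preserves fiber sequences with simply connected base \cite[Theorem 6.53]{Morel}, \cite[\S2.3]{AWW}. It preserves finite products and commutes with pullback along maps of motivic spaces \cite[Proposition 3.15]{HoyoisSix}.
\item[(M4)] If $Y$ is a pointed connected motivic space, then $\Omega_\G Y$ is connected and $\pi_i\Omega_\G Y=(\pi_iY)_{-1}$. The contraction $M\mapsto M_{-1}$ is exact \cite[Theorem 6.13 and Lemma 7.33]{Morel}.
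\end{enumerate}
We also use an elementary fact, valid over any field: in a fiber sequence of sheaves with connected base, if the base and the fiber are motivic spaces, then so is the total space. To see this, apply $\Hom(\A^1,-)$.

A pointed connected sheaf is \emph{simple} if $\pi_1$ is abelian and acts trivially on all $\pi_i$.

\begin{lem}\label{lem:simple}\leavevmode

\noindent{\em(i)} If $E$ is a connective presheaf of complexes and $m\geq1$, then $\Lmot\Omega^\infty(E[m])\simeq\Omega^\infty(LE[m])$.

\noindent{\em(ii)} A map $f$ of simple motivic spaces is an equivalence if $L\Z[f]$ is.

\noindent{\em(iii)} If $Y_\bullet$ is a simplicial object in simple motivic spaces, its realization as a sheaf is a motivic space. If each $Y_p$ is $(n-1)$-connected, then $\Omega^n_\T$ commutes with this realization.
\end{lem}

\begin{proof}
(i) By (M3), the spaces on the left form an $\Omega$-spectrum. It is $\A^1$-invariant and motivically equivalent to $E$.

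(ii) The map $f$ induces an equivalence on $\Maps(-,K(M,j))$ for every strictly $\A^1$-invariant $M$. Its source and target are limits of towers of principal fibrations classified by such spaces, so the Yoneda lemma applies.

(iii) Realization and $\Omega_\G$ preserve connectivity and fiber sequences with degreewise connected base. By the degreewise Postnikov tower, the claims that the realization is motivic and commutes with $\Omega_\G^n$ reduce to $Y_\bullet=K(M_\bullet,j)$. There the homotopy sheaves of the realization are the homology sheaves of $M_\bullet$, and we conclude by (M2) and (M4). Finally, $\Omega^n$ commutes with realizations of $(n-1)$-connected sheaves.
\end{proof}

\sssec{}\label{sssec:effective}
Call $Y\in\HH(k)_*$ \emph{$n$-effective} if $\widetilde H^*(Y,M)=0$ for every strictly $\A^1$-invariant $M$ with $M_{-n}=0$. This property is stable under colimits and cofiber extensions, and by (M4) it holds for $n$-fold $\T$-suspensions. It therefore holds for Thom spaces of vector bundles of rank $\geq n$. By stratifying $Z$ and applying purity \cite[\S3, Theorem 2.23]{MV}, we see that $[\A^n_U,Z]$ is an iterated extension of such Thom spaces, so it is $n$-effective.

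The space $\Lmot[\A^n_U,Z]$ is also $(n-1)$-connected. It is connected by (M1), because $[\A^n_U,Z]$ is a quotient of $\P^n_U/\P^{n-1}_U\simeq\T^n\wedge U_+$. Its $(n-1)$-truncation is then a motivic space by (M2). The space of maps from each of the above Thom spaces to this truncation is contractible, so the truncation map is null.

It follows that $\bB\sA$ is $n$-effective and $(n-1)$-connected for every $n$-framed space $\sA$. By \ref{sssec:colors}, it is $n$-connected if $\sA$ is objectwise connected.

\begin{lem}\label{lem:conservative}
The functor $\Omega^n_\T$ detects equivalences between $n$-effective spaces that are $(n-1)$-connected and simply connected. For $n\geq2$, $\HH_n(k)$ consists of the $(n-1)$-connected $n$-effective spaces. For $n\geq1$, $\HH_n^+(k)$ consists of the $n$-connected ones.
\end{lem}

\begin{proof}
Let $f$ be a map between such spaces, with fiber $E$, and suppose that $\Omega^n_\T f$ is an equivalence. Then so is $\Omega^n_\G f$, since its source and target are $(n-1)$-connected. Hence $(\pi_jE)_{-n}=0$ for all $j$. If $M=\pi_jE$ were the first nonzero homotopy sheaf, the relative Hurewicz theorem would give a nonzero class in the $M$-cohomology of the cofiber of $f$. This contradicts $n$-effectivity.

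For the other assertions, apply this to the counit $Y'\to Y$ of the coreflection onto $\HH_n(k)$ or $\HH^+_n(k)$. In the second case $\Omega^n_\T Y'\to\Omega^n_\T Y$ is a map of connected spaces that is an equivalence on loop spaces.
\end{proof}

\subsection{The scanning map}

\sssec{}\label{sssec:scaling}
We will use the following homotopy three times. Regard $\P^{n-1}\subset\P^n$ as the hyperplane at infinity and put
\[
\mathfrak m\colon(\P^n-0)\times\A^1\to\P^n-0,\qquad([x_0:x],t)\mapsto[tx_0:x].
\]
It fixes $\P^{n-1}$, is the identity at $t=1$, and has image $\P^{n-1}$ at $t=0$. If $Z\subset\A^n_U$ is finite over $U$, then $\mathfrak m^{-1}(Z)$ is contained in $\{(tz,t):z\in Z\}$, which is finite over $U\times\A^1$.

The functor $\bB$ has a right adjoint $\rho$, given by $\rho Y[V,Z]=\Maps([V,Z],Y)$.

\begin{prop}\label{prop:rho}
Let $Y\in\HH(k)_*$. Then $C\rho Y\simeq\Omega^n_\T Y\times E$, where the first factor is the term $Z=0$ and $E$ has a pointed $\A^1$-contraction. In particular $\Omega^n_\T Y\simeq|\rho Y|$. If $n\geq2$, then $\rho Y$ is grouplike.
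\end{prop}

\begin{proof}
For $Z\supset0$ finite over $U$, let $A_Z(U)=\Maps((\P^n_U-Z)/\P^{n-1}_U,Y)$, and let $A=\colim_ZA_Z$. The collapse maps $\P^n_U/\P^{n-1}_U\to[\A^n_U,Z]$ give a fiber sequence
\[
C\rho Y\to\Hom(\P^n/\P^{n-1},Y)\to A .
\]
The second map factors through $A_0$, which is contractible because $Y$ is $\A^1$-invariant. This gives the splitting with $E=\Omega A$, and $\mathfrak m$ contracts $A$.

Let $n\geq2$. Then $\pi_0\Omega^n_\T Y=\pi_n\Omega^n_\G Y$ is strictly $\A^1$-invariant. The class of $a_1\sqcup a_2$ is that of the composite
\[
\P^n_U/\P^{n-1}_U\to E_1\vee E_2\xrightarrow{(a_1,a_2)}Y,\qquad E_i=\Lmot[\A^n_U,Z_i].
\]
The $E_i$ are $(n-1)$-connected, so $\pi_n\Lmot(E_1\vee E_2)=\pi_nE_1\oplus\pi_nE_2$. By (M4), the class of the first map is the sum of its two projections. Hence $[a_1\sqcup a_2]=[a_1]+[a_2]$.
\end{proof}

\sssec{}\label{sssec:alpha}
We define the scanning map $\alpha$ as the composite $|\sA|\to|\rho\bB\sA|\simeq\Omega^n_\T\bB\sA$. By the above proof, it is induced by the collapse maps from $\P^n/\P^{n-1}$. One may equally use $(\P^1)^{\wedge n}$, since either choice inverts the equivalence $\Omega^n_\T Y\to|\rho Y|$.

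\section{Moving lemmas}\label{sec:moving}

The goal of this section is Proposition~\ref{prop:sc}, which says that $\alpha$ is an equivalence for objectwise simply connected $\sA$. In \S\ref{ssec:germs} and \S\ref{ssec:faces}, the field $k$ is infinite but need not be perfect.

\subsection{Generic germs}\label{ssec:germs}

\begin{lem}\label{lem:generic}
Let $(b,x,y)\colon Y\to S\times\A^n\times\A^d$ be a quasi-finite morphism of $k$-schemes of finite type such that the fibers of $b$ have dimension $\leq d$. Then there is a polynomial map $e\colon\A^n\to\A^d$ with $e(0)=0$ such that the locus $\{y=e(x)\}\subset Y$ is quasi-finite over $S$.
\end{lem}

\begin{proof}
Fix $r>\dim S$, and let $E$ be the affine space of such polynomial maps of degree $\leq r$. Evaluation at $r$ distinct nonzero points is a surjection $E\to(\A^d)^r$. Let $I\subset E\times Y^{\times_Sr}$ consist of the tuples $(e,p_1,\dots,p_r)$ such that the $x(p_i)$ are distinct and nonzero and $y(p_i)=e(x(p_i))$. Then
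\[
\dim I\leq(\dim S+rd)+(\dim E-rd)<\dim E+r .
\]
If a fiber of $\{y=e(x)\}\to S$ is infinite, then $x$ takes infinitely many values on it, so the fiber of $I$ over $e$ has dimension $\geq r$. Such $e$ lie in a proper closed subset of $E$.
\end{proof}

By taking disjoint unions, we can use the same $e$ for finitely many $Y$.

\sssec{}
A \emph{neighborhood} of $U\in\Sm_k$ is an \'etale map $W\to\A^n_U$ in $\Sm_k$ that is an isomorphism over the zero section. We write $x\colon W\to\A^n$ for the projection. A \emph{germ} $s$ from $U'$ to $U$ is a map to $U$ from a neighborhood $W'$ of $U'$, up to refinement. It has a value at the origin $s_0\colon U'\to U$ and a graph $\tilde s=(x,s)\colon W'\to\A^n_U$. Neighborhoods pull back along $\tilde s$, so germs can be composed.

Let $\Germ$ be the category of pairs $(U,D)$ with $D\subset\A^n_U$ constructible. A morphism $(U',D')\to(U,D)$ is a germ with a representative such that $\tilde s^{-1}(D)$ lies over $D'$. Call $D$ \emph{thin} if its fibers over $U$ are finite. For a presheaf $H$ on $\Germ$, define a presheaf on $\Sm_k$ by
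\[
\beta H(U)=\colim_{D\text{ thin}}H(U,D).
\]
The functor $\beta$ preserves colimits. It sends the presheaf represented by $(U,D)$ to the presheaf $J(U,D)$ of those germs $s$ from $U'$ to $U$ for which $\tilde s^{-1}(D)$ has finite fibers over $U'$, for some representative.

\begin{lem}\label{lem:J}
If $D\subset\A^n_U$ has codimension $\geq n$, then $s\mapsto s_0$ induces an equivalence $L\Z[J(U,D)]\simeq L\Z[U]$.
\end{lem}

\begin{proof}
The pullback of $J(U,D)\to U$ to an open subset $U_0$ is $J(U_0,D|_{U_0})$. So we may assume that there is an \'etale map $\pi\colon U\to\A^d$. A germ $s$ is then the same as a pair $(s_0,\sigma)$, where $\sigma=\pi s-\pi s_0$ is a germ to $\A^d$ vanishing at the origin. A polynomial map $e$ with $e(0)=0$ defines a natural homotopy of germs
\[
s_t=(s_0,(1-t)\sigma+te(x)).
\]
Let $\bar D\subset\A^n\times\A^d$ be the closure of the image of $D$, so that $\dim\bar D\leq d$. Given $s$, apply Lemma~\ref{lem:generic} to $S=U'\times\G_m$ and
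\[
Y=\{(w,t,z)\in W'\times\G_m\times\A^d:(x(w),z)\in\bar D\},\qquad y=\frac{z-\pi s_0-(1-t)\sigma}{t}.
\]
For the resulting $e$, the preimage of $D$ under $\tilde s_t$ has finite fibers over $U'\times\G_m$.

Given finitely many sections of $J(U,D)$, choose $e$ in this way for all of them and for the germ $(\mathrm{id}_U,0)$. Then $(\mathrm{id}_U,e)$ is a section $c$ of $J(U,D)\to U$. On the subpresheaf generated by the given sections, $s_t$ is a homotopy within $J(U,D)$ from the inclusion to $s\mapsto c(s_0)$. Every homology class of $\Lhtp\Z[J(U,D)]$ comes from such a subpresheaf, so the map to $\Lhtp\Z[U]$ is bijective on homology.
\end{proof}

\subsection{Blowing up faces}\label{ssec:faces}

\sssec{}
Let $X$ be smooth, with a strict normal crossings divisor $\partial X=\bigcup_iX_i$. Put $X_I=\bigcap_{i\in I}X_i$, with $X_\varnothing=X$, and let $\Z[X/\partial X]$ be the total cofiber of the cube $I\mapsto\Z[X_I]$. The next lemma is a form of Bloch's theorem on blowing up faces \cite{Bloch}. The use of the Hilbert scheme in its proof is borrowed from the construction of tropical compactifications \cite{Tevelev}.

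\begin{lem}\label{lem:faces}
Let $D\subset\A^n\times\Delta^m$ be thin. There is a composite $X\to\Delta^m$ of blow-ups of intersections of two boundary components with the following properties, where $\partial X$ is the preimage of $\partial\Delta^m$.

\noindent{\em(i)} The closure in $\A^n\times X$ of the preimage of $D$ meets each $\A^n\times X_I$ in codimension $\geq n$.

\noindent{\em(ii)} The map $\Z[X/\partial X]\to\Z[\Delta^m/\partial\Delta^m]$ is an $L$-equivalence.
\end{lem}

\begin{proof}
(i) The simplex $\Delta^m$ is open in $\P^m$, and its faces are cut out by the coordinate hyperplanes. So we may work with toric blow-ups $X\to\P^m$. Let $T$ be the dense torus. Call a closed subset $Z\subset\A^n\times X$ \emph{admissible} if $\dim Z\cap(\A^n\times O)\leq\dim O$ for each orbit $O$. Equivalently, the fibers of
\[
T\times Z\to X,\qquad(t,a,p)\mapsto tp,
\]
have dimension $\leq m$. The second description shows that admissibility survives pullback along further toric blow-ups. It is also stable under finite unions. We may therefore assume that $D$ lies over one orbit $O$ of $\P^m$.

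Let $\A^r\times O$ be the affine chart of $O$. The part of $X$ over this chart is a product $X'\times O$, with $\G_m^r$ dense in $X'$. Hence the preimage of $D$ lies in the closure of $\G_m^r\times D\subset\A^n\times T$. It now suffices to show that a closed subset $D'\subset\A^n\times T$ of dimension $\leq m$ has admissible closure $Z$ for some $X$.

Let $R\subset\P^n\times\P^m$ be the closure of $\{(a,t):(a,t^{-1})\in D'\}$, and consider the orbit map $p\mapsto pR$ from $T$ to the Hilbert scheme of $\P^n\times\P^m$. In an equivariant Pl\"ucker embedding it is given by monomials. A monomial ideal becomes principal after finitely many blow-ups of the allowed kind \cite{Goward}, so the orbit map extends to some $X$. We obtain a flat family in $\P^n\times\P^m\times X$ with fibers of dimension $\leq m$. The injective map $(t,a,p)\mapsto(a,t,tp)$ sends $T\times D'$, and hence $T\times Z$, into this family. Thus $Z$ is admissible.

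(ii) Consider a single blow-up $X'\to X$ with center $Y=X_1\cap X_2$ and exceptional divisor $E$. The intersection $X'_I$ of strict transforms is the blow-up of $X_I$ along $X_I\cap Y$. By smooth blow-up excision \cite[\S3, Remark 2.30]{MV},
\[
L\tZ[X'_I/(X'_I\cap E)]\simeq L\tZ[X_I/(X_I\cap Y)].
\]
Take total cofibers over $I$. On the left we get $L\Z[X'/\partial X']$. On the right we get $L\Z[X/\partial X]$, because $Y\subset X_1$ implies that the cube $I\mapsto\Z[X_I\cap Y]$ has zero total cofiber.
\end{proof}

\begin{prop}[Moving Lemma]\label{prop:moving}
Let $H$ be a presheaf of complexes on $\Germ$ such that $H(U,Z)=0$ whenever $Z$ is closed. If $\beta H$ is a sheaf, then $(L\beta H)(k)=0$.
\end{prop}

\begin{proof}
We have $(L\beta H)(k)=|\beta H(\Delta^\bullet)|$. A homology class of this complex comes from some skeleton. After shifting $H$, it is thus the image of the generator of $L\Z[\Delta^m/\partial\Delta^m]\simeq\Z[m]$ under a map
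\[
\xi\colon\Z[\Delta^m/\partial\Delta^m]\to\beta H .
\]
There are finitely many faces, so $\xi$ is defined using a single thin subset $D\subset\A^n\times\Delta^m$. Choose $X$ as in Lemma~\ref{lem:faces}, let $Z\subset\A^n\times X$ be the closure of the preimage of $D$, and let $D_I\subset Z_I$ be the preimages of $D$ and $Z$ in $\A^n\times X_I$.

Let $K$ and $K'$ be the total cofibers of the cubes $\Z[(X_I,D_I)]$ and $\Z[(X_I,Z_I)]$ of presheaves on $\Germ$. Pulling back $\xi$ to $X$ gives a map $K\to H$, and the restriction of $\xi$ to $\Z[X/\partial X]$ factors as
\[
\Z[X/\partial X]\to\beta K\to\beta H .
\]
The identity germs define a map $K'\to K$, and $\beta K'\to\beta K$ is an $L$-equivalence by Lemmas \ref{lem:J} and \ref{lem:faces}(i). But every map $K'\to H$ is null, since the $Z_I$ are closed. So $L\beta K\to L\beta H$ is null, and $L\xi$ is null by Lemma~\ref{lem:faces}(ii).
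\end{proof}

\subsection{The linear case}

\sssec{}\label{sssec:reduction}
The field $k$ is perfect again. By (M2), a map of presheaves of complexes is an $L$-equivalence as soon as the localization of its cofiber vanishes on all infinite finitely generated extensions $K$ of $k$. The presheaves below commute with essentially smooth base change. To prove that a map between them is an $L$-equivalence, we may therefore replace $k$ by $K$ and consider only sections over $\Spec k$. This makes \S\ref{ssec:germs} and \S\ref{ssec:faces} available.

\sssec{}\label{sssec:F}
Let $h=[V,Z']\in\Pair_n$, and let $F$ be the reduced free abelian sheaf on $h$. For a local scheme $W$, the group $F(W)$ is free on the maps $f\colon W\to V$ sending the closed point to $Z'$. Distinct maps remain distinct near every point of $W$, because $W$ is integral and $V$ is separated. Hence the support of $\sum m_ff$ is the union of the $f^{-1}(Z')$ with $m_f\neq0$.

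\begin{prop}\label{prop:linear}
The map of presheaves
\[
\colim_{Z\text{ finite over }U}\Gamma_Z(\A^n_U,F)\to R\Gamma(\P^n_U,\P^{n-1}_U;F)
\]
is an $L$-equivalence. The localization of its target is $\Omega^n_\T LF$.
\end{prop}

\begin{proof}
The last assertion holds because $R\Gamma(\P^n_U,\P^{n-1}_U;-)$ commutes with $\Lhtp$ on sheaves. For the first, we make the reduction of \ref{sssec:reduction}.

For $D\subset\A^n_U$, let $F_D$ be the subsheaf of $F$, on the small site of $\P^n_U$, of sections whose support lies over $D$. Let $F_\fin\subset F_\thin\subset F$ be the unions of the $F_D$ over all closed $D$ finite over $U$, and over all thin $D$. For $F'$ any of these sheaves, put
\[
\Psi F'(U)=R\Gamma_{0}(\A^n_U,F'),\qquad\Theta F'(U)=R\Gamma(\P^n_U,\P^{n-1}_U;F'),
\]
where $R\Gamma_0$ has support in the zero section. For finite $Z$, the sheaf $F_Z$ is supported on $Z$, which has no higher cohomology when $U$ is local. So the map in the statement is locally equivalent to $\Theta F_\fin\to\Theta F$. The cofiber of $\Psi F'\to\Theta F'$ is $R\Gamma((\P^n-0)_U,\P^{n-1}_U;F')$, and $\mathfrak m$ contracts it for $F'=F_\fin$ and for $F'=F$. It remains to treat the two maps
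\[
\Psi F_\fin\to\Psi F_\thin\to\Psi F .
\]

\emph{The first map.} For $(U,D)\in\Germ$ and $U_1\to U$ \'etale, let
\[
P_D(U_1)=\colim_{(W,Z)}R\Gamma_0(W,F_D/F_Z),
\]
where $W$ is a neighborhood of $U_1$ and $Z\subset W$ is a closed subset lying over $D$. Let $H(U,D)$ be the global sections of the sheafification of $P_D$ on $U$. A germ $s$ from $U'$ to $U$ lifts uniquely to a germ from $U_1\times_{U,s_0}U'$ to $U_1$ whose value at the origin is the projection. Pullback along these lifts makes $H$ a presheaf on $\Germ$. If $D$ is closed, then $P_D=0$.

Nisnevich cohomology commutes with filtered colimits, and a closed subset of $W$ is quasi-finite over $U_1$ if and only if it lies over a thin $D$. So $\beta H$ is the sheafification of
\[
U\mapsto\colim_{(W,Z),\ Z\text{ quasi-finite over }U}R\Gamma_0(W,F_\thin/F_Z).
\]
If $U$ is local, the connected component of such a $Z$ through the origin of the closed fiber is finite over $U$, and so is its image in $\A^n_U$. Hence $\beta H$ is the sheafified cofiber of the first map, and Proposition~\ref{prop:moving} applies.

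\emph{The second map.} For $W$ \'etale over $\A^n_U$, call $f\colon W\to V$ \emph{thin} if $f^{-1}(Z')$ is quasi-finite over $U$. Let $Q_U$ be the sheaf of pointed sets on the small site of $\A^n_U$ obtained from $W\mapsto V(W)$ by collapsing the thin maps. By \ref{sssec:F}, $F/F_\thin$ is the reduced free abelian sheaf on $Q_U$. These sheaves have Mayer--Vietoris sequences for open covers of $V$, as one sees on stalks. So we may assume that there is an \'etale map $\pi\colon V\to\A^d$. The closure $Z''$ of $\pi(Z')$ has dimension $\leq d-n$.

For a polynomial map $e\colon\A^n\to\A^d$, call $f$ \emph{$e$-good} if
\[
\{(w,t)\in W\times\G_m:\pi f(w)+te(x(w))\in Z''\}
\]
is quasi-finite over $U\times\G_m$. This condition is stable under pullback in $U$ and $W$. Let $Q^e_U\subset Q_U$ be the subsheaf generated by the $e$-good maps. Apply Lemma~\ref{lem:generic} to $Y=W\times\G_m\times Z''$ and $y=(z-\pi f(w))/t$. It shows that any finitely many maps $f$ are $e$-good for a common $e$. Hence every homology class of $\Lhtp\Psi(F/F_\thin)$ comes from some $Q^e$.

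It suffices to give a natural $\A^1$-nullhomotopy of $Q^e\subset Q$. Let $f$ be $e$-good. Since $\pi$ is \'etale, $\pi f+te(x)$ lifts uniquely to a map to $V$ extending $f$, on a small enough \'etale neighborhood of $W\times0$ in $W\times\A^1$. This lift is thin where $t\neq0$. It therefore glues with the base point on $W\times\G_m$ to a section of $Q_{U\times\A^1}$ over $W\times\A^1$. This section is $f$ at $t=0$ and the base point at $t=1$, and it is the base point throughout if $f$ is thin.
\end{proof}

\subsection{The simply connected case}

\sssec{}
To use Postnikov towers we need a left exact model for $\bB$. For $\sA\in\Pre_\Sigma(\Pair_n)$, put
\[
G\sA(U)=\colim_{(W,Z)}\sA[W,Z],
\]
where $W$ is a neighborhood of $U$ and $Z\subset W$ is closed and quasi-finite over $U$. Like $C$, the functor $G$ preserves sifted colimits and finite limits. The zero sections $U_+\to[W,Z]$ define a natural map $\epsilon\colon G\sA\to G\rho\bB\sA\to\bB\sA$.

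\begin{lem}\label{lem:G}
The map $L\tZ[\epsilon]$ is an equivalence. If $\sA$ is objectwise simply connected, then $\Lmot G\sA\simeq\bB\sA$.
\end{lem}

\begin{proof}
Both sides of $L\tZ[\epsilon]$ preserve sifted colimits, so let $\sA=[V,Z']$. Then $G\sA$ has the same stalks as $J(V,\A^n\times Z')/J(V-Z',\varnothing)$, and $\epsilon$ is evaluation at the origin. We conclude by \ref{sssec:reduction} and Lemma~\ref{lem:J}. In the second assertion both spaces are simply connected, by (M1) and \ref{sssec:colors}, so Lemma~\ref{lem:simple}(ii) applies.
\end{proof}

\begin{prop}\label{prop:sc}
If $\sA$ is objectwise simply connected, then $\alpha\colon|\sA|\to\Omega^n_\T\bB\sA$ is an equivalence.
\end{prop}

\begin{proof}
By \ref{sssec:pair} and \ref{sssec:colors}, we may work in $\Pre_\Sigma(\Pair_n)$. By (M1), (M3), and Lemma~\ref{lem:G}, the functors $|-|$ and $\bB$ preserve connectivity and fiber sequences of objectwise simply connected objects. Moreover, $\Omega^n_\T$ lowers connectivity by at most $n$. The objectwise Postnikov tower of $\sA$ consists of principal fibrations, so we are reduced to $\sA=K(\sN,m)$, where $m\geq2$ and $\sN$ is a product-preserving presheaf of abelian groups.

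The category of such $\sN$ has projective generators $\Z_\Sigma h$ for $h\in\Pair_n$. Here $\Z_\Sigma h[V,Z]$ is free on the morphisms $[V,Z]\to h$ with nonempty connected support, and a general morphism is identified with the sum of its components. The functor sending an abelian sheaf $F$ to the presheaf $[V,Z]\mapsto\Gamma_Z(V,F)$ has a left adjoint, which takes $\Z_\Sigma h$ to the sheaf $F$ of \ref{sssec:F}. By the description of supports given there, the unit identifies the stalks of $C\Z_\Sigma h$ with those of the source in Proposition~\ref{prop:linear}. Similarly, $G\Z_\Sigma h$ and $\tZ[Gh]$ have the same stalks.

Choose a resolution $P_\bullet\to\sN$ by sums of these generators, and let $F_\bullet$ be its image under the left adjoint. Applying Proposition~\ref{prop:linear} and Lemma~\ref{lem:G} termwise, we get
\[
LCP_\bullet\simeq\Omega^n_\T LF_\bullet,\qquad LGP_\bullet\simeq LF_\bullet .
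\]
Let $Y=\Omega^\infty(LF_\bullet[m])$. The unit gives a map $\sA\to\rho Y$. By Lemma~\ref{lem:simple}(i), the induced maps $|\sA|\to\Omega^n_\T Y$ and $\Lmot G\sA\to Y$ are equivalences. The second one and Lemma~\ref{lem:G} show that $\bB\sA\to Y$ is an equivalence, and then the first one is $\alpha$.
\end{proof}

\section{Adding configurations}\label{sec:adding}

In this section we define a multiplication on $|\sA|$ and show that its translations are invertible when $\sA$ is grouplike. The specialization map below plays the role of a tangential base point at infinity. The field $k$ need not be perfect.

\subsection{Specialization at infinity}

\sssec{}
For $U\in\Sm_k$, define pro-schemes
\[
U\langle\lambda\rangle=\lim_E\,(\A^1_U-E),\qquad U\langle\infty\rangle=\lim_E\,(\P^1_U-E),
\]
where $\lambda$ is the coordinate on $\A^1$ and $E\subset\A^1_U$ runs over the closed subsets finite over $U$ that contain the zero section. Note that $U\langle\lambda\rangle$ lies over $k(\lambda)$, and that it is $\Spec K(\lambda)$ if $U=\Spec K$.

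For a motivic space $X$, let $X^{\langle\lambda\rangle}$ and $X^{\langle\infty\rangle}$ be the sheafifications of $U\mapsto X(U\langle\lambda\rangle)$ and $U\mapsto X(U\langle\infty\rangle)$. Let $X^c\subset X^{\langle\lambda\rangle}$ be the image of $X$. It consists of the sections that are, locally on $U$, equivalent to one independent of $\lambda$.

\begin{lem}\label{lem:sp}
The map $X\to X^c$ has a retraction $\spe\colon X^c\to X$. It is natural in $X$, also for maps defined only over some $U_0\in\Sm_k$.
\end{lem}

\begin{proof}
Let $X^g\subset\Hom(\G_m,X)$ be the preimage of $X^c$. We claim that $X^g\to X^c$ is a motivic equivalence. Granting this, evaluation at $\lambda=1$ factors uniquely through $X^c$, and this defines $\spe$.

The scheme $(\P^1-0)_U\simeq\A^1_U$ is covered by $\G_m\times U$ and $\P^1_U-E$. Hence
\[
X\simeq\Hom(\G_m,X)\times_{X^{\langle\lambda\rangle}}X^{\langle\infty\rangle}.
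\]
So the fiber of $X^g\to X^c$ over a section $a\in X(U)$ is the fiber of $X\to X^{\langle\infty\rangle}$ over $a$. The homotopy $\mathfrak m$ for $\P^1$ gives maps $(U'\times\A^1)\langle\infty\rangle\to U'\langle\infty\rangle$ over $U'$, which are the identity at $t=1$ and factor through the section $\infty$ at $t=0$. They contract this fiber over $U$. Every section of $X^c$ is locally of the form $a$, so the claim follows by universality of colimits. The same construction works for $\A^1$-invariant sheaves on $(\Sm_k)_{/U_0}$.
\end{proof}

Since $X$ is $\A^1$-invariant, $\spe$ sends a section that extends to $\A^1_U$ to its value at $\lambda=0$, naturally in the section.

\subsection{The multiplication}

\sssec{}\label{sssec:mu}
Let $\sA$ be an $n$-framed space and $X=|\sA|$. Let $e_1,\dots,e_n$ be the standard basis of $k^n$. For $a,b\in C\sA(U)$, the supports of $a$ and $b+\lambda e_i$ have disjoint $i$th coordinates over $U\langle\lambda\rangle$. We obtain a map
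\[
C\sA\times C\sA\to X^{\langle\lambda\rangle},\qquad(a,b)\mapsto a\sqcup(b+\lambda e_i).
\]
If $\sA$ is objectwise connected, it clearly lands in $X^c$.

It also lands in $X^c$ if $n\geq2$ and $k$ is infinite. Indeed, let $U$ be local and $j\neq i$. The configuration $a\sqcup(b+\lambda e_i+te_j)$ is defined over $U\langle\lambda\rangle\times\A^1$, so its class in $X(U\langle\lambda\rangle)$ does not depend on $t\in k$. For all but finitely many $t$, the two supports have disjoint $j$th coordinates, and then the configuration extends to all $\lambda\in\A^1$.

In either case, composing with $\spe$ gives maps
\[
\mu_i\colon X\times X\to X,
\]
natural in $\sA$. On pairs whose supports have disjoint $j$th coordinates, for a fixed $j\neq i$, the map $\mu_i$ is naturally the disjoint union. The empty configuration is a two-sided unit, because $b+\lambda e_i$ is defined on all of $\A^1_U$. In particular, the base component of $X$ is simple.

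\begin{prop}\label{prop:mu}
Let $n\geq2$, let $k$ be infinite, and let $\sA$ be grouplike with $N=\pi_0|\sA|$.

\noindent{\em(i)} For $U$ local and $a\in C\sA(U)$, the translation $\mu_1(-,a)$ is an equivalence of $|\sA|$ over $U$.

\noindent{\em(ii)} For $S\in\Fin_*$, the $n$-framed space $S\wedge\sA$ is grouplike, and $\pi_0|S\wedge\sA|\simeq N\otimes\tZ[S]$.
\end{prop}

\begin{proof}
(i) Write $R^i_a=\mu_i(-,a)$. Suppose that $a$ and $b$ have disjoint first coordinates. For a configuration $c$ over $U'\to U$, put $y=c\sqcup(a+\lambda e_1)$. In $X(U'\langle\lambda\rangle)$ we have equivalences, natural in $c$,
\[
\mu_2(y,b)\simeq\mu_2(y,b+\lambda e_1)\simeq c\sqcup((a\sqcup b)+\lambda e_1).
\]
The first comes from $b\simeq b+\lambda e_1$ in $X(\A^1_U)$. The second holds because $y$ and $b+\lambda e_1$ have disjoint first coordinates. Since $\spe$ commutes with $R^2_b$, we get $R^2_bR^1_a\simeq R^1_{a\sqcup b}$. Symmetrically, $R^1_aR^2_b\simeq R^2_{a\sqcup b}$ if the second coordinates are disjoint.

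Given $a$, choose $b$ with $[b]=-[a]$, and translate it so that both conditions hold. Then $a\sqcup b$ is equivalent to the empty configuration in $X(U)$, so $R^2_b$ is inverse to $R^1_a$.

(ii) We first show that $[a\sqcup b]=\mu_1([a],[b])$ in any $n$-framed space, for $U$ local. Choose $w\in k^n$ such that the line through $w$ contains no difference of geometric points of the closed fibers of the two supports, and such that $a$ and $b+w$ have disjoint second coordinates. This is possible since $n\geq2$. Then $a\sqcup(b+tw)$ is defined for all $t\in\A^1$, so
\[
[a\sqcup b]=[a\sqcup(b+w)]=\mu_1([a],[b+w])=\mu_1([a],[b]).
\]
Keeping one color at a time defines a map $\pi_0|S\wedge\sA|\to N\otimes\tZ[S]$, which takes disjoint unions to sums. It is surjective, because configurations of different colors can be translated until they are disjoint. By \ref{sssec:colors} and the above formula, every class is an iterated $\mu_1$-product of the classes of its colors, so the map is injective.
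\end{proof}

\section{The recognition principle}\label{sec:recognition}

In this section we prove the main theorems, and $k$ is perfect. For a functor $\Phi$ from $\Fin_*$ to sheaves of spaces or complexes and a finite pointed simplicial set $K$, we write $\Phi\langle K\rangle$ for the realization of $\Phi(K_\bullet)$ as a sheaf. By a \emph{bouquet} we mean a finite wedge of copies of $S^2=\Delta^2/\partial\Delta^2$. We show that a functor with polynomial homology is detected on bouquets, and that both sides of the scanning map give such functors.

\subsection{Polynomial functors}

\sssec{}
Let $\Phi$ be a functor from $\Fin_*$ to abelian sheaves or to sheaves of complexes. Its cross effect $\crs_r\Phi$ is the summand of $\Phi(\{1,\dots,r\}_+)$ killed by each of the $r$ idempotents that send one element to the base point. Thus $\Phi(S)\simeq\bigoplus_{I\subset S-*}\crs_{|I|}\Phi$. We call $\Phi$ \emph{polynomial} if $\crs_r\Phi=0$ for large $r$.

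Polynomial functors to abelian sheaves are closed under subquotients, extensions, tensor products, $\mathrm{Tor}$, and composition with additive functors. They are also closed under $M\mapsto H_i(K(M,m))$ for $m\geq1$, since by the K\"unneth formula this operation has no cross effects of order greater than $i$.

\begin{lem}\label{lem:detect}
Let $\Phi$ be a functor from $\Fin_*$ to connective sheaves of complexes such that each $\pi_j\Phi$ is polynomial. If $\Phi\langle K\rangle=0$ for every bouquet $K$, then $\Phi=0$.
\end{lem}

\begin{proof}
Otherwise, let $j$ be minimal with $\pi_j\Phi\neq0$, and let $d$ be maximal with $M=\crs_d\pi_j\Phi\neq0$. Let $\Phi'(S_1,\dots,S_d)$ be the summand of $\Phi(S_1\vee\dots\vee S_d)$ killed by collapsing any one $S_i$. It is $j$-connective, and it vanishes if some $S_i=*$. By maximality of $d$, the functor $\pi_j\Phi'$ takes wedges to sums in each variable, so
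\[
\pi_j\Phi'(S_1,\dots,S_d)=M\otimes\tZ[S_1]\otimes\dots\otimes\tZ[S_d].
\]
The multisimplicial object $\Phi'(S^2,\dots,S^2)$ vanishes unless all $d$ degrees are $\geq2$. Its spectral sequence shows that $\pi_{j+2d}$ of its realization is $M$. But this realization is a retract of $\Phi\langle S^2\vee\dots\vee S^2\rangle=0$.
\end{proof}

\begin{lem}\label{lem:poly-loops}
Let $Y\in\HH(k)_*$ be simply connected, and let $X'_0(S)$ be the base component of $\Omega^n_\T\Lmot(S\wedge Y)$. Then each $\pi_jL\Z[X'_0(-)]$ is polynomial.
\end{lem}

\begin{proof}
The reduced homology sheaves of the sheaf $S\wedge Y$ are $\widetilde H_i(Y)\otimes\tZ[S]$, hence polynomial. The above closure properties are those needed in Serre's theory of classes of groups, and the spectral sequences of the Whitehead tower are natural in $S$. So the homotopy sheaves of $S\wedge Y$ are polynomial.

Apply $\Lmot$ to the Postnikov tower of $S\wedge Y$. By (M1), (M3), and Lemma~\ref{lem:simple}(i), each $\pi_j\Lmot(S\wedge Y)$ is a finite extension of subquotients of the sheaves $\pi_{j-i}L\pi_i(S\wedge Y)$, so it is polynomial. By (M4), the same holds for the homotopy sheaves of $X'_0(S)$. This space is simple, so the spectral sequences of its Postnikov tower show that its homology sheaves $H_i$ are polynomial. Finally, $\pi_jL\Z[X'_0(S)]$ is a finite extension of subquotients of the $\pi_{j-i}LH_i$.
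\end{proof}

\subsection{Collisions}

\sssec{}\label{sssec:charge}
Let $\sA$ be grouplike, with $N=\pi_0|\sA|$. This includes the objectwise connected case, where $N=0$. Put $X(S)=|S\wedge\sA|$. Recording the class of each color gives a map $X(S)\to N\otimes\tZ[S]$, which is natural in $S$ by \ref{sssec:colors}. Let $X_0(S)$ be its fiber over $0$.

\begin{prop}\label{prop:collisions}
Suppose that $n\geq2$ or that $\sA$ is objectwise connected. Then $\crs_rL\Z[X_0(-)]$ is $r/2$-connective. In particular, each $\pi_jL\Z[X_0(-)]$ is polynomial.
\end{prop}

\begin{proof}
Suppose first that $\sA$ is objectwise connected. By \eqref{eq:stalk}, the stalks of $\Z[C(S\wedge\sA)]$ are restricted tensor products of the complexes $\Z\oplus(\tZ[S]\otimes\tZ[\sA_z])$. The $r$th cross effect is a sum of terms with at least $r$ factors $\tZ[\sA_z]$, so it is $r$-connective.

Now let $n\geq2$. For $I\subset\{1,\dots,r\}$, let $F(I)\subset C(I_+\wedge\sA)$ consist of the configurations in which each color has class $0$. By (M3), $\Lmot F(I)=X_0(I_+)$. Separating colors makes
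\[
P(I)=F(I)\times\prod_{i\notin I}F(\{i\})
\]
a cube, contravariant in $I$. We claim that the total fiber $\tau_r$ of $L\Z[P]$ is $r/2$-connective.

Let us first deduce the proposition. Write $\crs_r$ for the cross effect in question. Erasing a color is an idempotent operation on $P$, and the summand of $L\Z[P]$ killed by all these operations is the cube $I\mapsto\crs_{|I|}\otimes\crs_1^{\otimes(r-|I|)}$. Its initial vertex $\crs_r$ has a finite filtration whose quotients are the total fibers of the faces $\{I'\subset I\}$. Such a total fiber is a retract of $\tau_{|I|}\otimes\crs_1^{\otimes(r-|I|)}$. Since $X_0(S^0)$ is connected, $\crs_1$ is $1$-connective. So each quotient has connectivity at least $|I|/2+r-|I|\geq r/2$.

The claim makes sense for any $\sA$ equipped with a map $C\sA\to N$, and $P$ commutes with sifted colimits of such objects. We may therefore assume that $\sA$ is representable. Then configurations have well-defined supports, and $P(I)\subset P(\varnothing)$ consists of the tuples whose members indexed by $I$ have pairwise disjoint supports. As $N$ is $\A^1$-invariant, $(\A^n)^r$ acts on $P(\varnothing)$ by translation. Pulling back the cube along the action map replaces $P(I)$ with a presheaf isomorphic to $P(I)\times(\A^n)^r$, so it does not change $\tau_r$. Now write $P(\varnothing)$ as a colimit of representables. We are reduced to the following statement. Let $Z_1,\dots,Z_r\subset\A^n_U$ be finite over $U$, and let $O_I\subset U\times(\A^n)^r$ be the open subset where the $Z_i+v_i$, $i\in I$, are pairwise disjoint. Then the total cofiber of $I\mapsto L\Z[O_I]$ is $3r/2$-connective.

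To a point of $U\times(\A^n)^r$ attach the graph on $\{1,\dots,r\}$ that has an edge $ij$ when $Z_i+v_i$ meets $Z_j+v_j$ over this point. Since $k$ is perfect, we can filter $U\times(\A^n)^r$ by open subsets whose successive differences are smooth and have constant graph. Consider such a stratum, and let $c$ be the number of components of its graph. Over a geometric point of $U$, the differences $v_i-v_j$ along a spanning forest take finitely many values. So the stratum has codimension $\geq n(r-c)$.

By purity, the stratum contributes to the total cofiber the tensor product of two complexes. One is the reduced chain complex of the Thom space of its normal bundle, which is $n(r-c)$-connective. The other has one generator in degree $|I|$ for each subset $I$ containing no edge. This second complex is a tensor product over the components of the graph. Each factor is $1$-connective, and the factor of an isolated vertex is acyclic. Thus only strata with $c\leq r/2$ contribute, and their connectivity is at least
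\[
n(r-c)+c\geq2r-c\geq3r/2.\qedhere
\]
\end{proof}

\subsection{The recognition principle}

\begin{thm}\label{thm:scan}
Suppose that $n\geq2$ and $\sA$ is grouplike, or that $n\geq1$ and $\sA$ is objectwise connected. Then $\alpha\colon|\sA|\to\Omega^n_\T\bB\sA$ is an equivalence.
\end{thm}

\begin{proof}
By \ref{sssec:effective}, $Y=\bB\sA$ is $(n-1)$-connected and simply connected. Keep the notation of \ref{sssec:charge}, and put $X'(S)=\Omega^n_\T\Lmot(S\wedge Y)$, with base component $X'_0(S)$. By (M4), $\pi_0X'(S)=N'\otimes\tZ[S]$, where $N'=(\pi_nY)_{-n}$. The scanning maps form a natural transformation $X\to X'$.

Let $k'=k$ if $k$ is infinite, and $k'=k(\lambda)$ otherwise. All our constructions commute with the essentially smooth base change to $k'$, and Section~\ref{sec:adding} applies over $k'$.

\emph{Step 1: $X_0(S)$ is connected and simple.} Over $k'$ this follows from \ref{sssec:mu} and Proposition~\ref{prop:mu}(ii). For every field $K$, Lemma~\ref{lem:sp} shows that $\pi_0$ of a motivic space at $K$ injects into its $\pi_0$ at $K(\lambda)$. So $X_0(S)$ is connected over $k$ by (M1), and it is simple by (M2). In particular, we have a map $X_0\to X'_0$.

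\emph{Step 2: $N\simeq N'$, and $X_0\langle K\rangle\simeq X'_0\langle K\rangle$ for every bouquet $K$.} We claim that over $k'$ there is a fiber sequence
\begin{equation}\label{eq:BF}
X_0\langle K\rangle\to X\langle K\rangle\to K(N\otimes H_2(K),2).
\end{equation}
This is trivial if $\sA$ is objectwise connected. Otherwise, let $E_\bullet$ be a stalk of $X(K_\bullet)$. By Proposition~\ref{prop:mu}, all components of $E_p$ are equivalent to the base component, hence simple, and $\mu_1$ induces bijections
\[
\pi_t(E_p,*)\times\pi_0E_p\simeq[S^t,E_p]\qquad(t\geq1),
\]
where the right side denotes free homotopy classes. They are natural in $p$, so $[S^t,E_\bullet]\to\pi_0E_\bullet$ is a Kan fibration. This is the $\pi_*$-Kan condition \cite[B.3.1]{BF}. By the theorem of Bousfield and Friedlander \cite[Theorem B.4]{BF}, realization then preserves the fiber of $E_\bullet\to\pi_0E_\bullet$, which proves the claim. Since $X'$ takes values in loop spaces, it has the same kind of fiber sequence.

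The fiber in \eqref{eq:BF} is a motivic space by Lemma~\ref{lem:simple}(iii), and the base is one because $N$ is strictly $\A^1$-invariant. So $X\langle K\rangle$ is a motivic space over $k'$, and it agrees with $|K\wedge\sA|$. Proposition~\ref{prop:sc} and Lemma~\ref{lem:simple}(iii) now give, over $k'$,
\[
X\langle K\rangle\simeq|K\wedge\sA|\simeq\Omega^n_\T\Lmot(K\wedge Y)\simeq X'\langle K\rangle .
\]
The simplicial sheaves $X_0(K_\bullet)$ and $X'_0(K_\bullet)$ are degreewise connected and trivial in degrees $0$ and $1$, so their realizations are $2$-connected. They are therefore the $2$-connected covers of the two sides, and they are equivalent over $k'$. The map $N\to N'$ is additive over $k'$, by naturality for the fold map, and looking at $\pi_2$ shows that it is bijective there. By (M2), both conclusions hold over $k$.

\emph{Step 3: $X_0\simeq X'_0$.} Let $\Phi(S)$ be the cofiber of $L\Z[X_0(S)]\to L\Z[X'_0(S)]$. Its homology sheaves are polynomial by Proposition~\ref{prop:collisions} and Lemma~\ref{lem:poly-loops}, and it vanishes on bouquets by Step 2. So $\Phi=0$ by Lemma~\ref{lem:detect}, and Lemma~\ref{lem:simple}(ii) applies.

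\emph{Step 4: the other components.} We now know that $\alpha$ is an isomorphism on $\pi_0$ and an equivalence on base components. This finishes the objectwise connected case. In the grouplike case, $\alpha$ is induced by the map $\sA\to\rho Y$ of grouplike $n$-framed spaces. Over $k'$ it therefore commutes with the translations of Proposition~\ref{prop:mu}(i), which identify every component of a stalk with the base component. Hence $\alpha$ is an equivalence over $k'$.

If $k$ is finite, it follows that $\alpha^{\langle\lambda\rangle}$ is an equivalence, so that $\alpha^c$ is a monomorphism. By Lemma~\ref{lem:sp}, $\alpha$ is a retract of $\alpha^c$. It is thus a monomorphism that is surjective on $\pi_0$, hence an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One implication in (i) is Theorem~\ref{thm:scan}. The other holds because $\rho\bB\sA$ is grouplike. In (ii), the condition is sufficient by (i). It is necessary by Proposition~\ref{prop:rho}, since $\rho Y$ extends $\Omega^n_\T Y$.

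For (iii), note that by \ref{sssec:effective}, Lemma~\ref{lem:conservative}, and Proposition~\ref{prop:rho}, we have an adjunction
\[
\bB:\Pre_\Sigma(\Disc_n)^\gp\rightleftarrows\HH_n(k):\rho .
\]
The composite $|\rho Y|\xrightarrow{\alpha}\Omega^n_\T\bB\rho Y\to\Omega^n_\T Y$ is the equivalence of Proposition~\ref{prop:rho}. By (i) and Lemma~\ref{lem:conservative}, the counit is an equivalence. So $\rho$ is fully faithful, and $\bB$ is the localization at the maps that it inverts. By the same two results, these are the maps in $\sW$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connected}]
Let $\rho^0Y$ be the objectwise base component of $\rho Y$. In the notation of Proposition~\ref{prop:rho}, $C\rho^0Y$ is the product of the objectwise base components of $\Omega^n_\T Y$ and $E$, and the second factor is still $\A^1$-contractible. Hence $|\rho^0Y|\simeq\Omega^n_\T Y$ whenever $\Omega^n_\T Y$ is connected. With Theorem~\ref{thm:scan}, this proves the first assertion. On objectwise connected $n$-framed spaces, $\bB$ takes values in $\HH_n^+(k)$ and has right adjoint $\rho^0$. We conclude as in the previous proof.
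\end{proof}

\section{Application to infinite loop spaces}\label{sec:app}

In this section we specialize to free $n$-framed spaces and let $n$ tend to infinity.

\subsection{Framed correspondences}

\sssec{}
Let $\mathrm{Fr}_n\colon\Pre_\Sigma(\Sm_k)_*\to\Pre_\Sigma(\Disc_n)$ be the left Kan extension along $U_+\mapsto[\A^n_U,0]$. Then $\bB\,\mathrm{Fr}_n=\Sigma^n_\T$. By Voevodsky's lemma, $C\,\mathrm{Fr}_n$ is the functor $\mathrm h^{\mathrm{efr},n}$ of equationally framed correspondences of level $n$ \cite[\S2.1]{EHKSY}. By \ref{sssec:alpha}, the scanning maps
\[
\Lmot\mathrm h^{\mathrm{efr},n}(X)\to\Omega^n_\T\Sigma^n_\T X
\]
are the usual collapse maps, which are compatible with suspension of correspondences. By Theorem~\ref{thm:scan}, they are equivalences for objectwise connected $X$. Taking the colimit over $n$, we obtain:

\begin{cor}[Garkusha--Panin]
If $X\in\Pre_\Sigma(\Sm_k)_*$ is objectwise connected, then $\Lmot\mathrm h^{\mathrm{efr}}(X)\simeq\Omega^\infty_\T\Sigma^\infty_\T X$.
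\end{cor}

\sssec{}
For $X=S^m\wedge\G^{\wedge q}\wedge U_+$ with $m\geq1$ and $q\geq0$, the spaces on the left make up the bispectrum of twisted framed motives of $U$. The corollary says that it is an $\Omega$-bispectrum in these degrees and that it represents $\Sigma^\infty_\T U_+$. These are the theorems of \cite{AGP} and \cite{GP} quoted as \cite[Theorems 3.4.5 and 3.4.6]{EHKSY}. The equivalence \eqref{eq:stable} is deduced in \cite[\S3.5]{EHKSY} from these two theorems, the comparison of equational and tangential framings, and strict $\A^1$-invariance for framed presheaves.

\end{document}
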